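\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Growth of Fourier sums in bounded orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N$ uniformly bounded orthonormal functions, we show that the least possible weak type $(1,1)$ norm of the maximal Fourier sum has order $\log\log N$. In every bounded orthonormal system, the Fourier sums of some integrable function exceed any prescribed rate $o(\log\log n)$ on a set of positive measure. Conversely, we construct a complete system with values $\pm1$ in which the Fourier sums of every integrable function are at most $(\log\log n)^{1+o(1)}$ almost everywhere. This gives the rate in Bochkarev's divergence theorem. It also shows that the lower bounds of Konyagin and Bochkarev for the trigonometric and Walsh systems, which are powers of $\log n$, do not extend to general bounded systems. The proof uses phase plane analysis for Walsh wave packets with random signs.
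\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Let $(\varphi_k)_{k\ge0}$ be an orthonormal system on a probability space $(X,\mu)$. We say that it is \emph{bounded by $M$} if $|\varphi_k(x)|\le M$ for all $k$ and $x$. In that case every $f\in L^1$ has Fourier sums
$$S_nf:=\sum_{k<n}\ip{f}{\varphi_k}\varphi_k\,,\qquad S_N^*f:=\max_{n\le N}|S_nf|\,.$$

For the trigonometric system, Hardy \cite{hardy} proved that $S_nf=o(\log n)$ a.e., and the problem of finding the true rate of growth goes back to his paper. Kolmogorov \cite{kolmogorov} showed that $S_nf$ may be unbounded a.e., and Chen \cite{chen} that it may exceed any rate $o(\log\log n)$. Konyagin \cite{konyagin} made an exponential improvement, to any rate $o(\sqrt{\log n/\log\log n})$, and a construction of Bochkarev \cite{bochkarev04} reaches $o(\sqrt{\log n})$ for the Walsh system. See \cite{gabdullin,masyutin} for recent work and further history.

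Kolmogorov's theorem does not depend on the special nature of the trigonometric system. Answering a question of Alexits and Olevski\u{\i}, Bochkarev \cite{bochkarev75} proved that in \emph{every} bounded orthonormal system some $f\in L^1$ has a Fourier series that diverges on a set of positive measure; see also \cite[Chapter 9]{kashin-saakyan}. Kazarian \cite{kazarian} determined how large a set of divergence can be guaranteed. It is then natural to ask what rate of growth is forced by boundedness alone, and in particular whether a power of $\log n$ is forced. We show that the answer is $\log\log n$.

\begin{theorem}\label{t.growth}
\textup{(i)} Let $(\varphi_k)$ be an orthonormal system bounded by $M$, and let $\psi$ be a positive nondecreasing sequence with $\liminf_n\psi(n)/\log\log n=0$. Then there is $f\in L^1$ such that $S_N^*f/\psi(N)$ is not bounded in measure, and
$$\limsup_{n\to\infty}\frac{|S_nf(x)|}{\psi(n)}=\infty\qquad\text{on a set of measure at least }M^{-2}\,.$$

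\textup{(ii)} There is a complete orthonormal system on $[0,1)$, with values $\pm1$, such that for every $f\in L^1$ we have $S_N^*f/\log\log N\to0$ in measure, and
\begin{equation}\label{e.ae}
S_nf(x)=o(\log\log n\cdot\log\log\log\log n)\qquad\text{a.e.}
\end{equation}
\end{theorem}

Theorem~\ref{t.growth} is a consequence of the following inequalities. Here $\log^{(k)}$ is the $k$-th iterate of the function $\max(1,\log t)$.

\begin{theorem}\label{t.main}
\textup{(i)} There is an absolute constant $c>0$ with the following property. Let $0<\delta<1$ and $N\ge N_0(M,\delta)$. If $\varphi_0,\dots,\varphi_{N-1}$ are orthonormal and bounded by $M$, then there is $f$ with $\|f\|_1\le1$ and
\begin{equation}\label{e.lower}
\mu\big(\{S_N^*f\ge c\,\delta M^{-2}\log\log N\}\big)\ge M^{-2}-\delta\,.
\end{equation}

\textup{(ii)} There is an orthonormal system on $[0,1)$, with values $\pm1$, whose first $4^n$ members span the step functions with steps $[t4^{-n},(t+1)4^{-n})$ for each $n$, and such that
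\begin{align}
\|S_N^*f\|_{L^{1,\infty}(v)}&\le C\log^{(2)}N\,\|f\|_{L^1(v)}\,,\qquad N\ge1\,,\label{e.weak}\\
\Big\|\sup_{m\ge1}\frac{|S_mf|}{\log^{(2)}m\,\log^{(4)}m}\Big\|_{L^{1,\infty}(v)}&\le C\|f\|_{L^1(v)}\label{e.weakall}
\end{align}
for every weight $v\in A_1$, and in particular for $v\equiv1$. The constant $C$ depends only on the $A_1$ constant of $v$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.growth} using Theorem~\ref{t.main}]
For (i), let $U_\kappa$, $\kappa=1,2,\dots$, be the set of $f\in L^1$ such that
$$\mu(\{S_N^*f>\kappa\psi(N)\})>M^{-2}-1/\kappa\qquad\text{for some }N\,.$$
This set is open, because $S_N^*$ is continuous from $L^1$ to $L^\infty$. To see that it is dense, fix $g\in L^1$ and $\eta>0$. Let $f_N$ be given by \eqref{e.lower} with $\delta=1/(2\kappa)$, and let $X_N$ be the set appearing there. For $x\in X_N$, the real numbers $t$ with $S_N^*(g+tf_N)(x)\le\kappa\psi(N)$ form a set of diameter at most
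$$\frac{2\kappa\psi(N)}{c\,\delta M^{-2}\log\log N}\,.$$
This is less than $\eta/(2\kappa)$ for a suitable large $N$. By Fubini's theorem, $g+tf_N\in U_\kappa$ for some $t\in[0,\eta]$.

By Baire's theorem there is $f\in\bigcap_\kappa U_\kappa$, and then $S_N^*f/\psi(N)$ is not bounded in measure. The sets $\{\sup_n|S_nf|/\psi(n)>\kappa\}$ decrease in $\kappa$ and have measure greater than $M^{-2}-1/\kappa$, so their intersection has measure at least $M^{-2}$.

Both claims in (ii) are trivial for the step functions in Theorem~\ref{t.main}(ii). These are dense in $L^1$, so the claims extend to all of $L^1$ by \eqref{e.weak} and \eqref{e.weakall}.
\end{proof}

The two parts of Theorem~\ref{t.main} determine the least weak type norm of $S_N^*$ up to a factor depending only on $M$. For $N=4^n$ this order is attained by a Hadamard matrix. Likewise, Theorem~\ref{t.growth} gives the exact rate for growth in measure. For growth almost everywhere the two parts differ by the fourfold logarithm in \eqref{e.ae}, and we do not know whether this factor can be removed. The measure $M^{-2}$ cannot be increased, since all the $\varphi_k$ may be supported on one set of that measure.

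Inequality \eqref{e.weak} also gives a convergence test that asks for very little smoothness. Let $\omega(f,t)=\sup_{0<u\le t}\int_0^{1-u}|f(x+u)-f(x)|\,dx$.

\begin{corollary}\label{c.dini}
If $f\in L^1$ and $\omega(f,t)=O\big((\log\log\frac1t)^{-1-\delta}\big)$ as $t\to0$ for some $\delta>0$, then the Fourier series of $f$ in the system of Theorem~\ref{t.main}\textup{(ii)} converges to $f$ a.e.
\end{corollary}

\begin{proof}
Let $N_r=4^{2^{2^r}}$. Then $S_{N_r}$ is a conditional expectation, so $S_{N_r}f\to f$ a.e. Also $\|f-S_{N_r}f\|_1\le2\omega(f,1/N_r)\le C2^{-r(1+\delta)}$. For $N_r\le m\le N_{r+1}$ we have $S_mf-S_{N_r}f=S_m(f-S_{N_r}f)$. By \eqref{e.weak}, the maximum over these $m$ of $|S_mf-S_{N_r}f|$ exceeds $1/r$ on a set of measure at most $Cr2^{-r\delta}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

The proof of the lower bound follows the plan of Bochkarev \cite{bochkarev75}, which combines his averaged estimate for Lebesgue functions with a random choice of point masses. To obtain a rate we must bound the number of blocks of the system that are needed to align the signs of these masses. Lemma~\ref{l.signs} does this by repeated splitting at a median.

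The upper bound is the main point of the paper. We start from the recursion that generates the Walsh wave packets (see \cite{thiele}) and attach an independent random sign to each tile. Random recursions of a similar kind occur in numerical linear algebra under the name of butterfly matrices \cite{trogdon,peca-medlin}. The signs do not disturb the geometry of the phase plane, so that trees, in the sense of Fefferman \cite{fefferman} and Lacey--Thiele \cite{lacey-thiele}, still give martingale transforms. They do destroy the group structure of the Walsh functions.

We then adapt the scheme by which Carleson \cite{carleson} proved $S_nf=o(\log\log n)$ for trigonometric series of functions in $L(\log L)^{1+\delta}$: count the tiles with large coefficients, and apply an exponential estimate to each of them. No such count is available for the classical systems when $f$ is merely integrable. For random signs we prove one in Lemma~\ref{l.count}, by a union bound of the kind used by Erd\H{o}s \cite{erdos} for Ramsey numbers. At each scale it applies to all of $f$ except the part carried by $O(\log\log N)$ generations of stopping intervals, and that part is estimated in $L^1$.

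\subsection{Notation}\label{s.notation}

(i) We write $\D_j$ for the collection of intervals $[t4^{-j},(t+1)4^{-j})\subset[0,1)$, and $\D=\bigcup_{j\ge0}\D_j$. The member of $\D_j$ containing $x$ is $I_j(x)$, and $E_j$ is the conditional expectation with respect to $\D_j$. The four children of $I\in\D$, from left to right, are $I^0,\dots,I^3$.

\noindent(ii) A weight $v$ on $[0,1)$ is in $A_1$, with constant $[v]$, if $v(I)/|I|\le[v]\operatorname{ess\,inf}_Iv$ for all intervals $I$, where $v(G)=\int_Gv$. In particular $L^1(v)\subset L^1$. By \cite{coifman-fefferman} there are $C,\beta>0$, depending only on $[v]$, such that
\begin{equation}\label{e.ainfty}
v(G)\le C\,(|G|/|I|)^\beta\,v(I)\qquad\text{for measurable }G\subset I\,.
\end{equation}

\noindent(iii) For $n\ge1$, we let $\ell_n$ be the least integer with $4^{\ell_n}\ge16n^3$. Thus
\begin{equation}\label{e.ell}
4^{\ell_n}<64n^3\,,\qquad\ell_n\ge\max(2,\,2\log n)\,.
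\end{equation}

\section{Lower bounds for bounded systems}\label{s.lower}

In this section we prove Theorem~\ref{t.main}(i).

\subsection{Large Dirichlet kernels}

The first lemma is a form of Bochkarev's inequality (see \cite[Chapter 9]{kashin-saakyan}). We include a short proof.

\begin{lemma}\label{l.kernel}
Let $\phi_1,\dots,\phi_B$ be orthonormal and bounded by $M$, and let $|c_k|\le M$. Then
$$\max_{1\le m\le B}\Big\|\sum_{k=1}^mc_k\phi_k\Big\|_1\ge\frac{\log B}{8M^2B}\sum_{k=1}^B|c_k|^2-\frac14\,.$$
\end{lemma}

\begin{proof}
Let $s_m=\sum_{k=1}^mc_k\phi_k$, with $s_0=0$, and put
$$Q=\sum_{0\le m<m'\le B}\frac{|s_m-s_{m'}|^2}{(m'-m)^2}\,.$$
At a point where $|s_m|\ge|s_{m'}|$ we have $|s_m-s_{m'}|\le\min(2|s_m|,M^2|m-m'|)$. Assigning each pair to the index with the larger modulus, we obtain
$$Q\le\sum_{m=1}^B2\int_0^\infty\min\Big(\frac{4|s_m|^2}{u^2},M^4\Big)\,du=8M^2\sum_{m=1}^B|s_m|\,.$$
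Let $\rho_k=\min(k,B+1-k)$. For each $1\le d\le\rho_k$ there are $d$ pairs with $m<k\le m'$ and $m'-m=d$. Hence orthogonality gives
$$\int Q\,d\mu\ge\sum_k|c_k|^2\log\rho_k\ge\log B\sum_k|c_k|^2-M^2\sum_k\log\frac B{\rho_k}\,.$$
The last sum is at most $2\log(B^B/B!)\le2B$. The lemma follows on comparing the two estimates for $Q$.
\end{proof}

\subsection{Selection of signs}

Let $y_1,\dots,y_q$ be random points of $X$ with law $\mu$, and let $\sigma_1,\dots,\sigma_q$ be uniform random signs, all independent.

\begin{lemma}\label{l.signs}
Let $P=4^q$, and let $F_0,\dots,F_{P-1}$ be pairwise orthogonal functions with $|F_p|\le K$. Put
$$Z=\max_{p<P}\Big|\frac1q\sum_{i=1}^q\sigma_iF_p(y_i)\Big|\,.$$
Then
$$\Ex Z\ge\frac1{4P}\sum_{p<P}\|F_p\|_1-2^{-q/2}K\,,\qquad\operatorname{Var}Z\le\frac{4K^2}q\,.$$
\end{lemma}

\begin{proof}
Changing one pair $(y_i,\sigma_i)$ changes $Z$ by at most $2K/q$. So $Z-\Ex Z$ is a sum of $q$ martingale differences bounded by $2K/q$, which gives the variance bound.

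For each $p$ choose a unimodular constant $\zeta_p$ such that $G_p=\operatorname{Re}(\zeta_pF_p)$ satisfies $\|G_p\|_1\ge\frac12\|F_p\|_1$. By orthogonality, for any set $\mathcal S$ of indices,
\begin{equation}\label{e.bessel}
\Big\|\sum_{p\in\mathcal S}G_p\Big\|_1\le\Big\|\sum_{p\in\mathcal S}\zeta_pF_p\Big\|_2\le K|\mathcal S|^{1/2}\,.
\end{equation}

Given the points $y_i$, we define partitions $\mathcal P_0,\dots,\mathcal P_q$ of $\{0,\dots,P-1\}$, starting from the trivial one. To obtain $\mathcal P_i$, order each $\mathcal S\in\mathcal P_{i-1}$ by the values $G_p(y_i)$, breaking ties by index, and split it into an upper and a lower half. Put $\sigma_i(p)=1$ on the upper halves and $\sigma_i(p)=-1$ on the lower halves. The partition $\mathcal P_{i-1}$ does not depend on $y_i$, and its members have at least $2^q$ elements.

Each sign vector equals $(\sigma_1(p),\dots,\sigma_q(p))$ for exactly $2^q$ indices $p$. Averaging over the signs alone, we therefore have
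\begin{equation}\label{e.signaverage}
\Ex_\sigma Z\ge\frac1q\sum_{i=1}^q\frac1P\sum_{p<P}\sigma_i(p)G_p(y_i)\,.
\end{equation}
Fix $\mathcal S\in\mathcal P_{i-1}$, write $g_p=G_p(y_i)$, and let $\gamma$ be a number separating the values on the two halves of $\mathcal S$. With all sums over $p\in\mathcal S$,
$$\sum|g_p|\le\sum|g_p-\gamma|+|\mathcal S||\gamma|\le2\sum|g_p-\gamma|+\Big|\sum g_p\Big|\,,$$
and consequently
$$\sum\sigma_i(p)g_p=\sum|g_p-\gamma|\ge\frac12\sum|g_p|-\frac12\Big|\sum g_p\Big|\,.$$
By \eqref{e.bessel}, the integral of the right side in $y_i$ is at least $\frac12\sum\|G_p\|_1-2^{-q/2}K|\mathcal S|$. Summing over $\mathcal S$ and inserting the result in \eqref{e.signaverage} proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}(i)}

Let $B$ be the largest integer with $B4^{B^2}\le N$, and put $q=B^2$ and $P=4^q$. For large $N$ we have $\log B\ge\frac13\log\log N$. Let
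$$\Lambda=\frac{\delta\log B}{256M^2}\,,\qquad a(x)=\frac1{PB}\sum_{k<PB}|\varphi_k(x)|^2\,,\qquad X_0=\{a\ge\delta/2\}\,.$$
Since $\int a\,d\mu=1$ and $a\le M^2$, we have $\mu(X_0)\ge M^{-2}-\delta/2$. Let $\nu$ be the random signed measure with mass $\sigma_i/q$ at each point $y_i$. Its Fourier sums are
$$S_m\nu(x)=\frac1q\sum_{i=1}^q\sigma_i\sum_{k<m}\varphi_k(x)\overline{\varphi_k(y_i)}\,.$$

Fix $x\in X_0$. Apply Lemma~\ref{l.kernel} to each of the $P$ consecutive blocks of length $B$, with coefficients $\varphi_k(x)$. We obtain integers $1\le m_p\le B$ such that the functions
$$F_p(y)=\sum_{pB\le k<pB+m_p}\varphi_k(x)\overline{\varphi_k(y)}\,,\qquad p<P\,,$$
satisfy
$$\frac1P\sum_{p<P}\|F_p\|_1\ge\frac{a(x)\log B}{8M^2}-\frac14\ge16\Lambda-\frac14\,.$$
They are pairwise orthogonal and bounded by $K=M^2B$. For large $N$, Lemma~\ref{l.signs} gives $\Ex Z\ge4\Lambda-2M^2\ge3\Lambda$ and $\operatorname{Var}Z\le4M^4$. Each $\int F_p\,d\nu$ is a difference of two Fourier sums of order at most $N$, so $Z\le2S_N^*\nu(x)$. By Chebyshev's inequality,
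$$\mathbb P\big(S_N^*\nu(x)\le\Lambda\big)\le4M^4/\Lambda^2\le\delta/2\qquad\text{for }N\ge N_0(M,\delta)\,.$$
Integrating over $x\in X_0$, we find that with positive probability
\begin{equation}\label{e.atoms}
\mu(\{S_N^*\nu>\Lambda\})\ge M^{-2}-\delta\,.
\end{equation}

It remains to replace $\nu$ by a function. Since $\mathbb C^N$ is separable, almost surely each of the sets
$$Y_i=\Big\{y:\max_{k<N}|\varphi_k(y)-\varphi_k(y_i)|<\frac\Lambda{2NM}\Big\}$$
has positive measure. Fix an outcome with this property and \eqref{e.atoms}, and let $f=q^{-1}\sum_i\sigma_i1_{Y_i}/\mu(Y_i)$. Then $\|f\|_1\le1$, and $|S_mf-S_m\nu|\le\Lambda/2$ for $m\le N$. This proves \eqref{e.lower} with $c=1/1536$.\qed

\medskip
The remaining sections are devoted to Theorem~\ref{t.main}(ii).

\section{Construction of the system}\label{s.system}

\subsection{Tiles and signed wave packets}

A \emph{tile} is a pair $(I,k)$ with $I\in\D$ and $k\ge0$ an integer. It stands for the rectangle $I\times[k/|I|,(k+1)/|I|)$ in the phase plane. Suppose that each tile is given a sign $\eps(I,k)=\pm1$, with $\eps(I,0)=1$. Let
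$$(H_{ab})_{0\le a,b\le3}=\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{pmatrix}.$$
We define wave packets by induction on the second index:
\begin{equation}\label{e.recursion}
w_{I,0}=1_I\,,\qquad w_{I,4k+a}=\sum_{b=0}^3H_{ab}\,\eps(I^b,k)\,w_{I^b,k}\,,\quad0\le a\le3\,.
\end{equation}
The two formulas agree when $k=a=0$, and $|w_{I,k}|=1_I$ for every tile. Our system is
$$\varphi_k:=w_{[0,1),k}\,.$$
If all signs equal $1$, it is the Walsh--Paley system. The signs will be chosen in Section~\ref{s.count}.

Since $H/2$ is an orthogonal matrix, the four functions $w_{I,4k+a}$ form an orthogonal basis for the span of the four functions $w_{I^b,k}$. By induction on $n$, the functions $w_{I,k}$ with $k<4^n$ are therefore an orthogonal basis for the functions on $I$ that are constant on the intervals of $\D$ of length $4^{-n}|I|$. In particular, $(\varphi_k)$ is a complete orthonormal system and $S_{4^n}=E_n$.

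\subsection{Fourier sums in the phase plane}

Let
$$\Pi_{I,k}f=|I|^{-1}\ip f{w_{I,k}}w_{I,k}\,,\qquad\Pi_{j,k}=\sum_{I\in\D_j}\Pi_{I,k}\,.$$
The change of basis just described gives $\Pi_{j+1,k}=\sum_{a=0}^3\Pi_{j,4k+a}$, and hence
\begin{equation}\label{e.blocks}
\Pi_{j,k}=S_{4^j(k+1)}-S_{4^jk}\,.
\end{equation}
For an integer $m\ge0$ we write $m_j=\lfloor m/4^j\rfloor$. By telescoping,
\begin{equation}\label{e.expansion}
S_m=\sum_{j\ge0}\Delta_{j,m}\,,\qquad\Delta_{j,m}:=S_{4^jm_j}-S_{4^{j+1}m_{j+1}}=\sum_{4m_{j+1}\le k<m_j}\Pi_{j,k}\,.
\end{equation}
The last sum has at most three terms. If $m<4^n$, then $\Delta_{j,m}=0$ for $j\ge n$.

\subsection{Stopping intervals}

From now on $v\in A_1$, and $f\in L^1(v)$ is real valued, which is no loss of generality. Let
$$\tau(x)=\inf\{j\ge0:E_j|f|(x)>1\}\,,\qquad\Omega=\{\tau<\infty\}\,.$$
The set $\Omega$ is the disjoint union of the \emph{stopping intervals}, that is, the maximal $Q\in\D$ on which the mean of $|f|$ exceeds $1$. This mean is at most $4$ unless $Q=[0,1)$, and $|f|\le1$ a.e.\ off $\Omega$. Also
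\begin{equation}\label{e.omega}
v(\Omega)\le\sum_Q\frac{v(Q)}{|Q|}\int_Q|f|\le[v]\,\|f\|_{L^1(v)}\,.
\end{equation}
For $\ell\ge1$ we define
$$A_\ell=\frac1\ell\sum_{j\ge0}E_j1_{\{j<\tau\le j+\ell\}}\,.$$
The next lemma is a weighted form of a standard martingale moment estimate (cf.\ \cite{garsia}).

\begin{lemma}\label{l.moments}
For every $\ell\ge1$ and $t>0$ we have $v(\{A_\ell>2[v]t\})\le v(\Omega)/(e^t-1)$.
\end{lemma}

\begin{proof}
Let $b_j=\ell^{-1}1_{\{j<\tau\le j+\ell\}}$ and $a_j=E_jb_j$, so that $\sum_jb_j\le1_\Omega$. If $Y\ge0$ is constant on the intervals of $\D_i$, then
$$\sum_{j\ge i}\int Ya_j\,v=\sum_{j\ge i}\int Yb_j\,E_jv\le[v]\int_\Omega Y\,v\,.$$
For an integer $p\ge1$ we have $A_\ell^p\le p!\sum_{j_1\le\dots\le j_p}a_{j_1}\cdots a_{j_p}$. We apply the last display to the sums over $j_p,j_{p-1},\dots,j_1$ in turn, and get $\int A_\ell^p\,v\le p!\,[v]^pv(\Omega)$. Summing the exponential series gives $\int(e^{A_\ell/(2[v])}-1)\,v\le v(\Omega)$, and the lemma follows.
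\end{proof}

\subsection{Reduction to a pointwise bound}

We now reduce Theorem~\ref{t.main}(ii) to the following statement.

\begin{proposition}\label{p.pointwise}
The signs can be chosen so that the following holds for all $v$ and $f$ as above. For each $n\ge1$ there is a set $G_n$ with $v(G_n)\le Cn^{-2}\|f\|_{L^1(v)}$ such that
\begin{equation}\label{e.pointwise}
\max_{m<4^n}|S_mf(x)|\le C\ell_n\big(1+A_{\ell_n}(x)\big)\,,\qquad x\notin\Omega\cup G_n\,.
\end{equation}
Here $C$ depends only on $[v]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}(ii) using Proposition~\ref{p.pointwise}]
Given $N$, take $n$ with $4^{n-1}\le N<4^n$, so that $\ell_n\le C\log^{(2)}N$. By \eqref{e.pointwise}, we have $S_N^*f\le C\log^{(2)}N$ outside $\Omega\cup G_n\cup\{A_{\ell_n}>2[v]\}$. By \eqref{e.omega} and Lemma~\ref{l.moments}, this set has $v$-measure at most $C\|f\|_{L^1(v)}$. Applying this to all positive multiples of $f$ gives \eqref{e.weak}.

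For \eqref{e.weakall} we remove the set
$$\Omega\cup\bigcup_{n\ge1}G_n\cup\bigcup_{r\ge1}\{A_{2^r}>4[v]\log(r+1)\}\,.$$
The $r$-th set in the last union has $v$-measure at most $v(\Omega)/(r^2+2r)$, so the total is again at most $C\|f\|_{L^1(v)}$. Given $m\ge1$, take $n$ with $4^{n-1}\le m<4^n$ and $r\ge1$ with $2^{r-1}<\ell_n\le2^r$. Since $\ell A_\ell$ is nondecreasing in $\ell$, we have $A_{\ell_n}\le2A_{2^r}$. Thus outside the removed set, for all $m$ at once,
$$|S_mf|\le C\ell_n\log(r+1)\le C\log^{(2)}m\,\log^{(4)}m\,.$$
Homogeneity now gives \eqref{e.weakall}.
\end{proof}

\section{Counting large coefficients}\label{s.count}

In this section we choose the signs. The property we need says that a function whose mass is evenly spread over $\ell_n$ generations of subintervals has few large coefficients, however concentrated it may be at finer scales.

\begin{definition}\label{d.admissible}
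The signs are \emph{admissible} if the following holds whenever $0\le j<n$ and $I\in\D_j$. If $g$ is a real integrable function with $E_{j+\ell_n}|g|\le1$ on $I$, then
\begin{equation}\label{e.count}
\#\Big\{k<4^{n-j}:|\ip g{w_{I,k}}|>\frac{|I|}n\Big\}\le4^{2\ell_n}\,.
\end{equation}
\end{definition}

\begin{remark}
The Walsh--Paley functions $W_k$ are very far from having this property. For $n>\ell=\ell_n$, the function $g=\sum_{k<4^{n-\ell}}W_{4^\ell k}$ is nonnegative and satisfies $E_\ell g=1$, but $4^{n-\ell}$ of its coefficients equal $1$.
\end{remark}

\begin{lemma}\label{l.count}
Let the signs $\eps(I,k)$, $k\ge1$, be independent and uniformly distributed. Then they are admissible with probability greater than $1-10^{-13}$.
\end{lemma}

\begin{proof}
Fix $n$, and write $\ell=\ell_n$ and $R=4^\ell$. Suppose that \eqref{e.count} fails for some $j$, $I$ and $g$. Then $4^{n-j}>R^2$, and in particular $j+\ell<n$.

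The map $k\mapsto\lfloor k/R\rfloor$ is $R$-to-one, so it takes more than $R$ values on the set in \eqref{e.count}. That set therefore contains indices $k_1,\dots,k_R$ for which the numbers $k_\alpha'=\lfloor k_\alpha/R\rfloor$ are distinct and nonzero. Let $\theta_\alpha$ be the sign of $\ip g{w_{I,k_\alpha}}$, and put $F=\sum_\alpha\theta_\alpha w_{I,k_\alpha}$. Let $J$ run over the $R$ intervals of $\D_{j+\ell}$ contained in $I$. Since $\int_J|g|\le|J|=|I|/R$,
$$\frac{R|I|}n<\int_IgF\le\frac{|I|}R\sum_J\max_J|F|\,.$$
The function $F$ is constant on the intervals of $\D_n$. Hence there are points $y_J\in J\cap4^{-n}\mathbb Z$ and signs $\eta_J$ such that
\begin{equation}\label{e.rectangle}
\sum_{\alpha=1}^R\sum_J\theta_\alpha\eta_J\,w_{I,k_\alpha}(y_J)>\frac{R^2}n\,.
\end{equation}

This inequality no longer involves $g$. We estimate its probability for fixed data $I,(k_\alpha),(\theta_\alpha),(y_J),(\eta_J)$ of the above form. Applying \eqref{e.recursion} $\ell$ times gives
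$$w_{I,k_\alpha}(y_J)=\xi_{\alpha,J}\,\eps(J,k_\alpha')\,w_{J,k_\alpha'}(y_J)\,,$$
where $\xi_{\alpha,J}$ is a product of entries of $H$ and of signs attached to intervals strictly containing $J$. The last factor is $\pm1$ and depends only on signs attached to intervals strictly contained in $J$.

Condition on all signs attached to intervals outside $\D_{j+\ell}$. The $R^2$ tiles $(J,k_\alpha')$ are distinct and have $k_\alpha'\ge1$, so the terms of \eqref{e.rectangle} are then $R^2$ independent uniform signs. By Hoeffding's inequality and $R\ge16n^3$, the probability of \eqref{e.rectangle} is at most
$$\exp\Big(-\frac{R^2}{2n^2}\Big)\le e^{-8nR}\,.$$

There are at most $4^n$ choices of $I$, at most $(2\cdot4^n)^R$ choices of $(k_\alpha,\theta_\alpha)_\alpha$, and at most $(2\cdot4^n)^R$ choices of $(y_J,\eta_J)_J$. The product of these numbers is at most $2^{8nR}\le e^{6nR}$. So the condition in Definition~\ref{d.admissible} fails for this $n$ with probability at most $e^{-2nR}\le e^{-32n^4}$. The sum over $n\ge1$ is less than $10^{-13}$.
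\end{proof}

\section{An exponential estimate for trees}\label{s.tree}

For a tile $(I,k)$ with $I\in\D_j$, we define
$$T_{I,k}f:=\sum_{k'<k}\Pi_{I,k'}f\,.$$
By \eqref{e.blocks} and \eqref{e.expansion}, for every $m$ with $m_j=k$,
\begin{equation}\label{e.tree}
T_{I,k}f=1_I\,S_{4^jk}f=1_I\sum_{i\ge j}\Delta_{i,m}f\,.
\end{equation}
Thus $T_{I,k}$ is the sum over the tree with top $(I,k)$. The following estimate holds for any choice of signs.

\begin{lemma}\label{l.tree}
There are absolute constants $C_0,c_0>0$ such that for every tile $(I,k)$ and every $t>0$,
$$|\{x\in I\setminus\Omega:|T_{I,k}f(x)|>t\}|\le C_0e^{-c_0t}|I|\,.$$
\end{lemma}

\begin{proof}
Let $I\in\D_j$, $m=4^jk$ and $w=w_{I,k}$. If $J\in\D_i$ and $J\subset I$, then repeated use of \eqref{e.recursion} shows that $w=\pm w_{J,m_i}$ on $J$, with a constant sign. Write $m_i=4m_{i+1}+a_J$. For $0\le a<a_J$, another application of \eqref{e.recursion} gives
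$$w\cdot w_{J,4m_{i+1}+a}=\pm h_{J,a}\,,\qquad h_{J,a}:=\sum_{b=0}^3H_{a_Jb}H_{ab}1_{J^b}\,.$$
The signs $\eps(J^b,m_{i+1})$ have disappeared because they occur in both factors. Each $h_{J,a}$ has modulus $1_J$, has mean zero, and is constant on the children of $J$. For fixed $J$ these functions are orthogonal, so the whole family $(h_{J,a})$ is orthogonal. By \eqref{e.tree} and \eqref{e.expansion},
\begin{equation}\label{e.haar}
w\,T_{I,k}f=\sum_{J\in\D,\,J\subset I}\ \sum_{a<a_J}|J|^{-1}\ip{fw}{h_{J,a}}h_{J,a}\,,
\end{equation}
and this sum is finite.

We may assume that $I\not\subset\Omega$, so that every stopping interval meeting $I$ is strictly contained in $I$. Let $g$ be obtained from $fw$ by replacing it with its mean on each such stopping interval. Then $|g|\le4$ a.e. Let $u$ be the right side of \eqref{e.haar} with $g$ in place of $fw$.

If $J\subset I$ contains a point outside $\Omega$, then each stopping interval meeting $J$ lies in a child of $J$, and so $\ip{fw}{h_{J,a}}=\ip g{h_{J,a}}$. It follows that $|T_{I,k}f|=|u|$ on $I\setminus\Omega$.

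The function $u$ has mean zero on $I$. For $J_0\in\D$ with $J_0\subset I$, Bessel's inequality gives
$$\int_{J_0}\Big|u-\frac1{|J_0|}\int_{J_0}u\Big|^2=\sum_{J\subset J_0}\sum_{a<a_J}\frac{|\ip g{h_{J,a}}|^2}{|J|}\le\int_{J_0}|g|^2\le16|J_0|\,.$$
So the BMO norm of $u$ with respect to the intervals of $\D$ in $I$ is at most $4$. The lemma now follows from the John--Nirenberg inequality.
\end{proof}

\section{Proof of Proposition~\ref{p.pointwise}}\label{s.proof}

Fix admissible signs, which exist by Lemma~\ref{l.count}. Fix $n\ge1$ and write $\ell=\ell_n$. For $0\le j<n$ let
$$f_j=f\,1_{\{\tau>j+\ell\}}\,.$$
The set $\{\tau>j+\ell\}$ is a union of intervals of $\D_{j+\ell}$ on which the mean of $|f|$ is at most $1$. Hence $E_{j+\ell}|f_j|\le1$.

\medskip
\noindent\underline{Step 1: Selection of tops.} Let $0\le j<n$, $I\in\D_j$ and $k<4^{n-j}$. We call the tile $(I,k)$ \emph{large} if $|\ip{f_j}{w_{I,k}}|>|I|/n$. We call it a \emph{top} if there is a large tile $(I,k^*)$ with $\lfloor k^*/4\rfloor=\lfloor k/4\rfloor$. Let $\mathbf T$ be the set of tops.

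By \eqref{e.count} and \eqref{e.ell}, each interval $I$ carries at most $4\cdot4^{2\ell}\le Cn^6$ tops. If it carries one at all, then $|I|<n\int_I|f|$, and therefore $v(I)\le n[v]\int_I|f|\,v$. Summing over $I\in\D_j$ and over the $n$ values of $j$, we obtain
\begin{equation}\label{e.tops}
\sum_{(I,k)\in\mathbf T}v(I)\le Cn^8\|f\|_{L^1(v)}\,.
\end{equation}

\medskip
\noindent\underline{Step 2: The exceptional set.} Let $C_1=5/(\beta c_0)$, with $\beta$ from \eqref{e.ainfty} and $c_0$ from Lemma~\ref{l.tree}, and put
$$G_n=\bigcup_{(I,k)\in\mathbf T}\{x\in I\setminus\Omega:|T_{I,k}f(x)|>C_1\ell\}\,.$$
By Lemma~\ref{l.tree}, \eqref{e.ainfty} and \eqref{e.ell}, the set belonging to $(I,k)$ has $v$-measure at most $Ce^{-5\ell}v(I)\le Cn^{-10}v(I)$. Together with \eqref{e.tops}, this gives
$$v(G_n)\le Cn^{-2}\|f\|_{L^1(v)}\,.$$

\medskip
\noindent\underline{Step 3: The pointwise bound.} Let $x\notin\Omega\cup G_n$ and $m<4^n$. Let $j_0$ be the least $j<n$ for which $(I_j(x),m_j)$ is a top, and put $j_0=n$ if there is none. If $j_0<n$, then \eqref{e.tree} shows that all the scales $j\ge j_0$ belong to the single tree with this top. So in either case
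\begin{equation}\label{e.fine}
\Big|\sum_{j\ge j_0}\Delta_{j,m}f(x)\Big|\le C_1\ell\,.
\end{equation}

Now let $j<j_0$ and $I=I_j(x)$. Since $x\notin\Omega$, we have $\tau>j$ on all of $I$, and so
$$f=f_j+f\,1_{\{j<\tau\le j+\ell\}}\qquad\text{on }I\,.$$
As $(I,m_j)$ is not a top, none of the tiles $(I,k)$ with $4m_{j+1}\le k<m_j$ is large. The set $I\cap\{j<\tau\le j+\ell\}$ is a union of stopping intervals, on each of which the mean of $|f|$ is at most $4$. Thus for each of these at most three tiles,
$$|\Pi_{I,k}f(x)|=\frac{|\ip f{w_{I,k}}|}{|I|}\le\frac1n+4E_j1_{\{j<\tau\le j+\ell\}}(x)\,.$$
Summing over $k$ and over $j<j_0$ gives
\begin{equation}\label{e.coarse}
\sum_{j<j_0}|\Delta_{j,m}f(x)|\le3+12\,\ell A_\ell(x)\,.
\end{equation}
By \eqref{e.expansion}, \eqref{e.fine} and \eqref{e.coarse},
$$|S_mf(x)|\le C_1\ell+3+12\,\ell A_\ell(x)\,.$$
This is \eqref{e.pointwise}. Proposition~\ref{p.pointwise} is proved, and with it Theorem~\ref{t.main}.\qed

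\end{document}
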